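\documentclass[10pt,reqno,oneside]{article}
\usepackage{amsmath,amsthm,mathtools,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\ns}{\nabla_{\Sigma}}
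\newcommand{\lec}{\lesssim}

\begin{document}
\title{Global controllability of the 3D Euler equations\\ with an uncontrolled wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 3D incompressible Euler equations in a smooth bounded domain with an impermeable wall, driven by a force supported in an arbitrarily small open set. We prove that every smooth initial velocity admits such a force for which the solution stays smooth for all time. Moreover, in any prescribed time, the velocity can be steered to any smooth target, approximately in $L^r$ for $r<\infty$, and exactly outside an arbitrarily thin layer at the wall. We also identify the targets that can be approached in $W^{1,r}$. The total unsigned flux of vorticity through each component of the wall must not increase, and the circulations must be preserved on the components where this flux is initially zero. As a consequence, Coron's theorem on approximate controllability from an arbitrary part of the boundary extends from two to three dimensions.
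\end{abstract}

\noindent{\em Keywords:\/} Euler equations, controllability, blow-up, inflow-outflow problem, return method

\section{Introduction}\label{sec_intro}
We are concerned with the forced incompressible Euler equations
\begin{align}
\begin{split}
u_t+(u\cdot\nabla)u+\nabla p&=f,\\
\nabla\cdot u&=0,
\end{split}
\label{euler}
\end{align}
in a bounded connected domain $\Omega\subset\R^3$ with $C^\infty$ boundary $\Sigma$, which we call the wall. The wall is impermeable,
\begin{equation}\label{slip}
u\cdot\nn=0\qquad\text{on }\Sigma.
\end{equation}
The force $f$ is a control, and it must be supported in a given nonempty open set $O\subset\Omega$. In the boundary version of the problem, $f=0$ and \eqref{slip} is dropped on a nonempty open set $\Gamma\subset\Sigma$, through which the fluid may enter and leave. We write $\omega=\curl u$.

The question of which states a fluid can reach under such controls goes back to J.-L.~Lions~\cite{L}. For the Euler equations, the basic results were obtained by the return method.

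\begin{Theorem}[Coron \cite{C1}, Glass \cite{G1}]\label{T_old}
Consider the boundary control problem in a smooth bounded connected domain of $\R^d$, where $d\in\{2,3\}$. Let $T>0$, and let $u_0,u_1$ be smooth, divergence-free, and tangent to the boundary. If $\Gamma$ meets every component of the boundary, then some solution satisfies $u(0)=u_0$ and $u(T)=u_1$. If $d=2$ and $\Gamma$ is arbitrary, then there are solutions with $u(0)=u_0$ and with $u(T)$ arbitrarily close to $u_1$ in $L^r$, for any $r<\infty$.
\end{Theorem}

For $d=2$, Glass \cite{G2} improved $L^r$ to $W^{1,r}$ when $u_0$ and $u_1$ have the same circulations around the uncontrolled components. For $d=3$ and arbitrary $\Gamma$, Glass and Horsin \cite{GH} controlled the motion of a set of particles over a short time. On the torus, approximate controllability by finitely many Fourier modes is due to Agrachev and Sarychev \cite{AS} in 2D and to Nersisyan \cite{N} in 3D. Surveys can be found in \cite[Chapter~6]{C2} and~\cite{G3}.

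To our knowledge, the three-dimensional counterpart of the last assertion of Theorem~\ref{T_old} has remained open, both for boundary and for interior controls. The obstacle is blow-up. The proof in \cite{G1} sweeps all the vorticity out of the domain before it has time to grow. However, a particle on an uncontrolled component of $\Sigma$ never leaves that component, so its vorticity cannot be removed. This is harmless in 2D, but in 3D a wall is exactly where the singularity of Chen and Hou \cite{CH} forms (see also \cite{ABC} for recent work on Euler singularities). Thus it was not known whether \emph{any} control keeps the solution smooth up to a given time~$T$. We show that such a control always exists, and we determine which states can be approached.

Our approach is related to the treatment of the inflow-outflow problem by Kukavica, O\.za\'nski, and Xu~\cite{KOX}. They show that, outside the analytic class, the incoming vorticity is a free datum which is not determined by the normal velocity. They obtain the normal derivatives of $\omega$ on the inflow boundary from this datum, one order at a time, by restricting the equation to the boundary. We use the free incoming vorticity at the edge of $O$, and a similar recursion at the wall. There the boundary is characteristic, and the free datum is the \emph{wall pressure} $\pi=p|_\Sigma$. The trace $v=u|_\Sigma$ solves
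\begin{equation}\label{wall}
v_t+D_vv+\ns\pi=0\qquad\text{on }\Sigma,
\end{equation}
where $D$ is the covariant derivative on $\Sigma$, and each further Taylor coefficient of $u$ in the normal direction solves a \emph{linear} transport equation on~$\Sigma$. If $\pi$ is chosen so that \eqref{wall} becomes the 2D Euler equation on $\Sigma$, then none of the coefficients blows up. Since we do not work with analytic functions, the Taylor series need not converge. It defines a smooth solution of \eqref{euler} whose force vanishes to infinite order on $\Sigma$, and such a force can be imitated by vorticity flowing out of~$O$.

Let $\cX$ be the space of divergence-free fields in $C^\infty(\overline\Omega)$ which satisfy~\eqref{slip}. For $u_0\in\cX$, we denote by $\cR_T(u_0)$ the set of final values $u(T)$ of all smooth solutions to \eqref{euler}--\eqref{slip} on $[0,T]\times\overline\Omega$ with $u(0)=u_0$ and $f\in C_c^\infty((0,T)\times O)$.

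\begin{Theorem}[Global controllability from any open set]\label{T_main}
Let $u_0,u_1\in\cX$, with vorticities $\omega_0,\omega_1$, and let $T>0$ and $r\in[1,\infty)$.
\begin{enumerate}[(i)]
\item The set $\cR_T(u_0)$ is nonempty, and its closure in $L^r(\Omega)$ contains $u_1$.
\item There exists $M>0$ with the following property. For all $\varepsilon>0$ and $k\geq3$, there is a solution $u\in C([0,T];C^k(\overline\Omega))$ to \eqref{euler}--\eqref{slip}, with $f\in C([0,T];C^{k-1}(\overline\Omega))$ compactly supported in $(0,T)\times O$, such that
\[
u(0)=u_0,\qquad u(T)=u_1\ \text{ on }\{\dist(\cdot,\Sigma)\geq\varepsilon\},\qquad \|u(T)\|_{L^\infty}\leq M.
\]
\item The closure of $\cR_T(u_0)$ in $W^{1,r}(\Omega)$ contains $u_1$ if and only if every component $S$ of $\Sigma$ satisfies
\begin{equation}\label{flux}
\int_S|\omega_1\cdot\nn|\leq\int_S|\omega_0\cdot\nn|
\end{equation}
and, in the case when $\omega_0\cdot\nn\equiv0$ on $S$, also
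\begin{equation}\label{circ}
\oint_{c}(u_1-u_0)\cdot\dd x=0\qquad\text{for all closed curves }c\subset S.
\end{equation}
\end{enumerate}
\end{Theorem}

Part (iii) fails for $r=\infty$. If $u_0=0$, then $\omega$ vanishes on $\Sigma$ at all times, while \eqref{flux}--\eqref{circ} allow every $u_1$ with $u_1|_\Sigma=0$. Our controls are large, and we do not estimate their size. We record two consequences of the theorem.

\begin{Corollary}[Blow-up can always be prevented]\label{cor_global}
For every $u_0\in\cX$, there is a smooth force supported in $(0,\infty)\times O$ for which the solution to \eqref{euler}--\eqref{slip} with $u(0)=u_0$ is smooth on $[0,\infty)\times\overline\Omega$.
\end{Corollary}

To see this, apply part (i) on each interval $[n,n+1]$. The pieces join smoothly because the forces vanish near integer times.

\begin{Corollary}[Boundary control]\label{cor_bdry}
Let $\Gamma\subset\Sigma$ be nonempty and open. For all $u_0,u_1\in\cX$, $T,\varepsilon>0$, and $r\in[1,\infty)$, there is a smooth solution to \eqref{euler} on $[0,T]\times\overline\Omega$ with $f=0$ such that
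\[
u\cdot\nn=0\ \text{ on }\Sigma\setminus\Gamma,\qquad u(0)=u_0,\qquad\|u(T)-u_1\|_{L^r}<\varepsilon.
\]
\end{Corollary}

This is the last assertion of Theorem~\ref{T_old} for $d=3$. It follows by enlarging $\Omega$ across $\Gamma$, see Section~\ref{sec_bdry}.

\section{Proof of Theorem~\ref{T_main}}\label{sec_proof}
We deduce the theorem from five propositions, whose proofs occupy Sections~\ref{sec_taylor}--\ref{sec_exact}. We set $z\coloneqq\dist(\cdot,\Sigma)$, and we let $\cX_c$ consist of the elements of $\cX$ with compact support in~$\Omega$. A smooth field is \emph{flat} if all its derivatives, including the one of order zero, vanish on~$\Sigma$. In $\Omega$ and on $\Sigma$, we identify vector fields with $1$-forms, and $\Phi_*a$ always denotes the push-forward of $a$ \emph{as a $1$-form} by a diffeomorphism~$\Phi$.

\medskip
\noindent\texttt{Step 1.} We pass to the closure of the reachable set.

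\smallskip
Let $\cA_T(a)$ be the closure of $\cR_T(a)$ in $C^\infty(\overline\Omega)$. Then
\begin{equation}\label{trans}
b\in\cA_s(a)\ \text{ and }\ c\in\cA_t(b)\qquad\text{imply}\qquad c\in\cA_{s+t}(a).
\end{equation}
In fact, fix a control which drives $b$ close to $c$ in $H^k$. By stability (Lemma~\ref{L_stab}), it does the same for all data near $b$, and these include elements of~$\cR_s(a)$.

\medskip
\noindent\texttt{Step 2.} We replace flat forces by controls (Section~\ref{sec_inflow}).

\begin{Proposition}\label{P_flat}
If $u$ is a smooth solution to \eqref{euler}--\eqref{slip} on $[0,T]$ whose force is flat, then $u(T)\in\cA_T(u(0))$.
\end{Proposition}

\noindent\texttt{Step 3.} We extend solutions of the wall equation into the domain (Section~\ref{sec_taylor}).

\begin{Proposition}\label{P_lift}
Let $(v,\pi)$ be a smooth solution to \eqref{wall} on $[0,T]$, and let $u_0\in\cX$ satisfy $u_0|_\Sigma=v(0)$. Then there is a smooth solution to \eqref{euler}--\eqref{slip} on $[0,T]$, with a flat force, such that $u(0)=u_0$ and $u|_\Sigma=v$.
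\end{Proposition}

By a \emph{wall trajectory} on $[0,T]$ we mean a continuous concatenation of finitely many smooth solutions to \eqref{wall}, with arbitrary smooth pressures. For every wall trajectory $v$ starting from $u_0|_\Sigma$, there is $\bar u\in C([0,T];\cX)$ such that
\begin{equation}\label{key}
\bar u|_\Sigma=v\qquad\text{and}\qquad\bar u(t)+\cX_c\subset\cA_t(u_0)\quad\text{for }t\in(0,T].
\end{equation}
To obtain $\bar u$, we apply Proposition~\ref{P_lift} successively on the intervals $[t_i,t_{i+1}]$ where $v$ is smooth. If $t\in(t_i,t_{i+1}]$ and $w\in\cX_c$, then $s\mapsto\bar u(s)+\frac{s-t_i}{t-t_i}w$ coincides with $\bar u$ near $\Sigma$, so it solves \eqref{euler}--\eqref{slip} on $[t_i,t]$ with a flat force. Hence \eqref{key} follows from Proposition~\ref{P_flat} and~\eqref{trans}.

\medskip
\noindent\texttt{Step 4.} We control the wall equation (Section~\ref{sec_wall}).

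\smallskip
Let $\Diff_0(\Sigma)$ be the group of diffeomorphisms of $\Sigma$ isotopic to the identity. For a smooth tangent field $v_0$ on $\Sigma$, set
\[
\Orb(v_0)\coloneqq\{\Phi_*v_0+\ns q\colon\Phi\in\Diff_0(\Sigma),\ q\in C^\infty(\Sigma)\}.
\]
In terms of the Lie derivative of $1$-forms, \eqref{wall} reads $v_t+\mathcal L_vv=\ns(|v|^2/2-\pi)$. Thus every wall trajectory obeys Kelvin's law,
\begin{equation}\label{kelvin}
v(t)\in\Orb(v(0)).
\end{equation}

\begin{Proposition}\label{P_wall}
For every $v_0$ and $T>0$, each element of $\Orb(v_0)$ is a $C^\infty$ limit of final values of wall trajectories on $[0,T]$ starting from~$v_0$. In particular, such trajectories exist.
\end{Proposition}

\begin{Proposition}\label{P_orbit}
If $u_0,u_1\in\cX$ satisfy the conditions in Theorem~\ref{T_main}(iii), then $u_1|_\Sigma$ lies in the closure of $\Orb(u_0|_\Sigma)$ in $C^\gamma(\Sigma)$, for every $\gamma\in(0,1)$.
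\end{Proposition}

\noindent\texttt{Step 5.} We prove (i).

\smallskip
Take any wall trajectory on $[0,T]$ starting from $u_0|_\Sigma$, and let $\bar u$ be as in~\eqref{key}. Lemma~\ref{L_cut} provides linear maps $L_\varepsilon\colon\cX\to\cX$ such that
\begin{equation}\label{Leps}
L_\varepsilon w=w\ \text{ near }\Sigma,\qquad L_\varepsilon w=0\ \text{ on }\{z\geq\varepsilon\},\qquad\|L_\varepsilon w\|_{L^\infty}\leq C\|w\|_{L^\infty},
\end{equation}
with $C$ independent of the small parameter~$\varepsilon$. Set $b_\varepsilon(t)\coloneqq u_1+L_\varepsilon(\bar u(t)-u_1)$. Then $b_\varepsilon(t)-\bar u(t)\in\cX_c$, and so
\begin{equation}\label{beps}
b_\varepsilon(t)\in\cA_t(u_0),\qquad b_\varepsilon(t)=u_1\ \text{ on }\{z\geq\varepsilon\},\qquad\|b_\varepsilon(t)\|_{L^\infty}\leq M-1
\end{equation}
for $t\in(0,T]$, with $M$ independent of $\varepsilon$ and~$t$. In particular, $b_\varepsilon(T)\to u_1$ in $L^r$ as $\varepsilon\to0$, which gives~(i).

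\medskip
\noindent\texttt{Step 6.} We prove (ii), using a short final correction (Section~\ref{sec_exact}).

\begin{Proposition}\label{P_exact}
Let $K\subset\Omega$ be compact, $k\geq3$, and $R>0$. There exist $\tau_0,C>0$ such that, for all $\tau\in(0,\tau_0]$ and all $a,b\in\cX$ with $C^{k,1/2}$ norms at most $R$, there is a solution on $[0,\tau]$ satisfying
\[
u(0)=a,\qquad u(\tau)=b\ \text{ on }K,\qquad\|u(\tau)-b\|_{L^\infty}\leq C(\|a-b\|_{L^\infty}+\tau).
\]
The solution and its force have the regularity stated in Theorem~\ref{T_main}(ii), and the force is compactly supported in $(0,\tau)\times O$.
\end{Proposition}

We may assume that $\varepsilon$ is small. We take $K=\{z\geq\varepsilon\}$ and $R=1+\sup_t\|b_\varepsilon(t)\|_{C^{k,1/2}}$, and we fix $\tau<\min\{\tau_0,T,1,(2C)^{-1}\}$. Let $b=b_\varepsilon(T-\tau)$. By \eqref{beps}, there is $a\in\cR_{T-\tau}(u_0)$ with $\|a-b\|_{C^{k,1/2}}\leq\tau$. Steering $u_0$ to $a$ and then applying Proposition~\ref{P_exact} gives~(ii).

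\medskip
\noindent\texttt{Step 7.} We prove (iii).

\smallskip
The trace $v$ of a controlled solution solves \eqref{wall}, and its exterior derivative is $\omega\cdot\nn$ times the area form. By \eqref{kelvin}, the integral $\int_S|\omega\cdot\nn|$ is conserved. If it vanishes, then $v$ is closed on $S$ and its cohomology class is conserved. Convergence in $W^{1,r}(\Omega)$ implies convergence of the traces in $L^1(\Sigma)$. Under such convergence the total variation of $\dd v$ is lower semicontinuous and a fixed cohomology class is preserved. Hence \eqref{flux}--\eqref{circ} are necessary.

For the converse, we may assume that $r>1$, and we fix $\gamma\in(1-1/r,1)$. By Step~4 and \eqref{key}, there are $u^n\in\cX$ such that $u^n+\cX_c\subset\cA_T(u_0)$ and $u^n|_\Sigma\to u_1|_\Sigma$ in $C^\gamma(\Sigma)\subset W^{1-1/r,r}(\Sigma)$. We use two facts from \cite[Chapter~III]{Ga}. Boundary data in $W^{1-1/r,r}(\Sigma)$ with zero flux have divergence-free extensions with controlled $W^{1,r}$ norm, and $\cX_c$ is dense in the divergence-free fields of $W^{1,r}_0(\Omega)$. The first fact gives divergence-free fields $e^n\to0$ in $W^{1,r}$ with $u_1-u^n-e^n\in W_0^{1,r}$. By the second, the $W^{1,r}$ distance from $u_1$ to $u^n+\cX_c$ is at most $\|e^n\|_{W^{1,r}}$. This completes the proof of Theorem~\ref{T_main}.

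\medskip
Section~\ref{sec_prelim} collects standard tools. The recursion at the wall is carried out in Section~\ref{sec_taylor}, and the controls are built in Section~\ref{sec_inflow}. Section~\ref{sec_wall} deals with \eqref{wall}, Section~\ref{sec_exact} with the final correction, and Section~\ref{sec_bdry} with Corollary~\ref{cor_bdry}.

\section{Preliminaries}\label{sec_prelim}
The Leray projector $\PP$ of $\Omega$ is bounded on $H^k$ and on $C^{k,1/2}$ for $k\geq0$. Divergence-free fields tangent to $\Sigma$ satisfy the div-curl estimates
\begin{equation}\label{divcurl}
\|w\|_{H^k}\lec_k\|\curl w\|_{H^{k-1}}+\|w\|_{L^2},\qquad
\|w\|_{C^{k,1/2}}\lec_k\|\curl w\|_{C^{k-1,1/2}}+\|w\|_{L^2}
\end{equation}
for $k\geq1$. We write $a\simeq b$ if $a-b$ is a gradient in $\Omega$, so the first equation in \eqref{euler} is $u_t+\curl u\times u\simeq f$. If $(u,f)$ is a solution on $[0,1]$, then
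\begin{equation}\label{scale}
\bigl(\tau^{-1}u(t/\tau),\ \tau^{-2}f(t/\tau)\bigr)
\end{equation}
is a solution on $[0,\tau]$. In $\Omega$, the push-forward satisfies
\begin{equation}\label{cauchy}
(\Phi_*a)\circ\Phi=(\nabla\Phi)^{-T}a,\qquad(\curl\Phi_*a)\circ\Phi=\frac{\nabla\Phi\,\curl a}{\det\nabla\Phi}.
\end{equation}
If $\Phi_t$ is the flow of a field $V$, then $m=(\Phi_t)_*a$ solves
\begin{equation}\label{lie}
m_t+\curl m\times V+\nabla(m\cdot V)=0.
\end{equation}

Smooth data and a smooth force generate a unique local smooth solution to \eqref{euler}--\eqref{slip}, which continues as long as its $H^3$ norm is bounded \cite{BB,Te,F}. The same is true for the Burgers equation $v_t+D_vv=f$ on $\Sigma$, which is symmetric hyperbolic \cite[Chapter~16]{Ta}.

\begin{Lemma}[Stability]\label{L_stab}
Let $k\geq3$. For either of these two equations, the difference $w=u-\bar u$ of smooth solutions with forces $f$ and $\bar f$ satisfies
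\begin{equation}\label{stab}
\frac{\dd}{\dd t}\|w\|_{H^k}\lec_k\bigl(\|\bar u\|_{H^{k+1}}+\|w\|_{H^k}\bigr)\|w\|_{H^k}+\|f-\bar f\|_{H^k}.
\end{equation}
In particular, suppose that $\|\bar u\|_{H^{k+1}}\leq R$ on $[0,T]$ and that $e\coloneqq\|w(0)\|_{H^k}+\|f-\bar f\|_{L^1(0,T;H^k)}$ is small in terms of $k,R,T$. Then $u$ exists on $[0,T]$, and $\|w\|_{H^k}\lec_{k,R,T}e$ there.
\end{Lemma}

\begin{proof}
For the Euler equations, $w_t+\PP(u\cdot\nabla w+w\cdot\nabla\bar u)=\PP(f-\bar f)$. We have $\dv(u\cdot\nabla w)=\p_iu_j\p_jw_i$ in $\Omega$ and $(u\cdot\nabla w)\cdot\nn=-w\cdot(u\cdot\nabla\nn)$ on~$\Sigma$. Thus the estimate for the Neumann problem gives
\[
\|(I-\PP)(u\cdot\nabla w)\|_{H^k}\lec_k\|u\|_{H^k}\|w\|_{H^k}.
\]
The usual $H^k$ estimate for transport by the tangent field $u$ now yields~\eqref{stab}. For the Burgers equation only the transport estimate is needed. The last claim follows from Gronwall's inequality and a continuity argument.
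\end{proof}

We fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. We also fix $z_0>0$ such that normal coordinates identify $\{z\leq z_0\}$ with $\Sigma\times[0,z_0]$.

\begin{Lemma}[Localization at the wall]\label{L_cut}
For $\varepsilon\in(0,z_0)$, there are continuous linear maps $L_\varepsilon\colon\cX\to\cX$ satisfying~\eqref{Leps}.
\end{Lemma}

\begin{proof}
The flux $2$-form $\beta$ of $w\in\cX$ is closed, and its pull-back to $\Sigma$ vanishes. By the homotopy formula, the $1$-form $A=\int_0^z\iota_{\p_z}\beta\,\dd z'$ satisfies $\curl A=w$ for $z\leq z_0$. Since $|A|\leq Cz\|w\|_{L^\infty}$, we may take $L_\varepsilon w\coloneqq\curl(\chi(z/\varepsilon)A)$.
\end{proof}

\section{Induction for the Taylor coefficients at the wall}\label{sec_taylor}
This section contains the proof of Proposition~\ref{P_lift}. We extend scalar and $\R^3$-valued functions on $\Sigma$ as constants along the normals. The symbol $O(z^j)$ stands for $z^j$ times a function of $(t,x)$ which is smooth near~$\Sigma$. For a tangent field $a$ on $\Sigma$ and $j\geq0$, set
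\begin{equation}\label{Ej}
E_ja\coloneqq\curl\Bigl(\chi(z/\delta_j)\frac{z^{j+1}}{j+1}\,a\times\nabla z\Bigr)=z^ja+O(z^{j+1}),
\end{equation}
where we used $\nabla z\times(a\times\nabla z)=a$. Then $E_ja\in\cX$. The numbers $\delta_j\in(0,z_0)$ do not affect any Taylor coefficient on $\Sigma$, and we choose them at the end.

For $j\geq1$, we construct a smooth path $u^{(j)}\colon[0,T]\to\cX$ and a smooth function $p^{(j)}$ such that
\begin{equation}\label{ind}
u^{(j)}(0)=u_0,\qquad u^{(j)}|_\Sigma=v,\qquad f^{(j)}\coloneqq u^{(j)}_t+(u^{(j)}\cdot\nabla)u^{(j)}+\nabla p^{(j)}=O(z^j).
\end{equation}
We start with $u^{(1)}\coloneqq u_0+E_0(v(t)-v(0))$. By \eqref{wall}, the tangential part of $u^{(1)}_t+(u^{(1)}\cdot\nabla)u^{(1)}+\nabla\pi$ vanishes on~$\Sigma$. Writing its trace as $\rho_0\nabla z$, we set $p^{(1)}\coloneqq\chi(z/\delta_0)(\pi-z\rho_0)$, and \eqref{ind} holds for $j=1$.

Assume \eqref{ind} for some $j\geq1$, and expand
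\[
f^{(j)}=z^jF_j+O(z^{j+1}),\qquad u^{(j)}\cdot\nabla z=\kappa z+O(z^2),
\]
where $F_j$ and $\kappa$ are smooth on $[0,T]\times\Sigma$. Let $w=E_ja$, with a time-dependent tangent field $a$ to be determined. Since $w\cdot\nabla z=O(z^{j+1})$, we have $(w\cdot\nabla)w=O(z^{2j})$, which is $O(z^{j+1})$. Also, the operator $\p_t+u^{(j)}\cdot\nabla$ preserves the class $O(z^{j+1})$. Therefore the force of the pair $(u^{(j)}+w,p^{(j)})$ is
\begin{equation}\label{bracket}
z^j\bigl(F_j+a_t+(v\cdot\nabla)a+(a\cdot\nabla)v+j\kappa a\bigr)+O(z^{j+1}).
\end{equation}
Denoting by $F_j^{\mathrm{tan}}$ the tangential part of $F_j$, we define $a$ by
\begin{equation}\label{hier}
a_t+D_va+D_av+j\kappa a=-F_j^{\mathrm{tan}},\qquad a(0)=0.
\end{equation}
Along the flow of $v$, this is a linear ordinary differential equation with smooth coefficients. Hence $a$ is smooth on all of $[0,T]\times\Sigma$. The bracket in \eqref{bracket} is now of the form $\rho_j\nabla z$, and so
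\[
u^{(j+1)}\coloneqq u^{(j)}+E_ja,\qquad p^{(j+1)}\coloneqq p^{(j)}-\chi(z/\delta_j)\frac{z^{j+1}}{j+1}\rho_j
\]
satisfy \eqref{ind} with $j+1$ in place of~$j$.

It remains to sum the series, as in Borel's lemma. For $j\geq1$, the two corrections made at the $j$-th step have norms at most $C_j\delta_j$ in $C^{j-1}([0,T]\times\overline\Omega)$, where $C_j$ is independent of all the~$\delta_i$. We choose $\delta_j\leq2^{-j}/C_j$. Then $(u^{(j)},p^{(j)})$ converges in $C^\infty$ to a pair $(u,p)$ with $u(0)=u_0$ and $u|_\Sigma=v$. Its force is the $C^\infty$ limit of $f^{(j)}$, and it is flat by~\eqref{ind}. This proves Proposition~\ref{P_lift}.

\section{Inflow of vorticity from the control region}\label{sec_inflow}
We turn to Proposition~\ref{P_flat}. Outside $O$, the fluid solves an inflow-outflow problem, and we use its two boundary data separately. The normal velocity creates a potential flow which carries particles into $O$ and back, and the incoming vorticity decides what these particles bring with them. The first two lemmas are a form of the return method of \cite{C1,G1}.

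\begin{Lemma}[A return flow]\label{L_return}
Let $K\subset\Omega$ be compact. There exists $G\in C_c^\infty((0,1)\times O)$ such that the flow $\Phi_t$ of $U\coloneqq\PP G$ satisfies $\Phi_1=\mathrm{id}$ and has the following property. There are finitely many $\varphi_j\in C_c^\infty(\Omega)$ with $\sum_j\varphi_j=1$ on $K$, and $\theta_j\in C^\infty([0,1])$ equal to $0$ near $0$ and to $1$ near $1$, such that
\begin{equation}\label{visit}
\Phi_t(\supp\varphi_j)\subset O\qquad\text{for }t\in\supp\theta_j'.
\end{equation}
\end{Lemma}

\begin{proof}
Fix a ball $B$ with $\overline B\subset O$, and set $\mathcal P\coloneqq\{\PP g\colon g\in C_c^\infty(B)\}$. We claim that the values of these fields span $\R^3$ at each $x\in\Omega\setminus\overline B$. Suppose that $\xi\in\R^3$ is orthogonal to all of them, and let $h$ solve $\Delta h=\dv(\xi\delta_x)$ with $\p_\nn h=0$ on~$\Sigma$. Writing $\PP g=g-\nabla q$, where $\Delta q=\dv g$ and $\p_\nn q=0$, we get from Green's formula that
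\[
0=\xi\cdot\PP g(x)=-\xi\cdot\nabla q(x)=-\int_\Omega\nabla h\cdot g .
\]
Thus $\nabla h=0$ in $B$, and hence in $\Omega\setminus\{x\}$, where $h$ is harmonic. If $\xi\neq0$, then $h$ has a dipole singularity at $x$, which is a contradiction.

Let $W\subset\Omega$ be the set of points which are mapped into $O$ by some finite composition of flows of fields in~$\mathcal P$. It is open and contains~$O$. If $x\in\Omega\setminus O$, then by the claim and the inverse function theorem, such compositions map $x$ to every point of a neighborhood of~$x$. Hence $W$ is also closed in $\Omega$, and so $W=\Omega$.

We cover $K$ by finitely many open sets, each of which is mapped into $O$ by one composition, and we take a subordinate partition of unity~$\varphi_j$. To each $j$ we assign its own subinterval of $(0,1)$. In it we run the fields of the $j$-th composition one after another, each multiplied by a bump function of time. We then pause, and afterwards run the same motion backwards. We let $\theta_j$ increase from $0$ to $1$ during the pause.
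\end{proof}

Since $\curl U=\curl G$, the field $U$ is itself a controlled solution:
\begin{equation}\label{FU}
U_t+\curl U\times U\simeq F\coloneqq G_t+\curl G\times U\in C_c^\infty((0,1)\times O).
\end{equation}

\begin{Lemma}[Impulses]\label{L_kick}
Let $a\in\cX$ and $g\in C_c^\infty(\Omega)$. For all small $\tau>0$ there is $a_\tau\in\cR_\tau(a)$, such that $a_\tau\to a+\PP g$ in $C^\infty(\overline\Omega)$ as $\tau\to0$.
\end{Lemma}

\begin{proof}
We apply Lemma~\ref{L_return} with $K=\supp g$, and we set
\[
w(t)\coloneqq\PP(\Phi_t)_*\Bigl(a+\sum_j\theta_j(t)\varphi_jg\Bigr),\qquad H(t)\coloneqq\sum_j\theta_j'(t)(\Phi_t)_*(\varphi_jg).
\]
Then $w(0)=a$ and $w(1)=a+\PP g$, while $w_t+\curl w\times U\simeq H$ by~\eqref{lie}. Hence $U+\tau w$ is a solution with the force $f_\tau+\tau^2\curl w\times w$, where
\[
f_\tau\coloneqq F+\tau(H+\curl G\times w).
\]
By \eqref{visit}, we have $f_\tau\in C_c^\infty((0,1)\times O)$. By Lemma~\ref{L_stab}, the solution with the datum $\tau a$ and the force $f_\tau$ exists on $[0,1]$ for small~$\tau$. For each $k$, its $H^k$ distance from $U+\tau w$ is at most $C_k\tau^2$ as $\tau\to0$. The rescaling \eqref{scale} finishes the proof.
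\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_flat}]
Since the force $f$ is flat, $\chi(z/\delta)f\to0$ in $C^\infty$ as $\delta\to0$. By Lemma~\ref{L_stab}, and since $\cA_T(u(0))$ is closed, we may thus assume that $f$ vanishes in a neighborhood of $[0,T]\times\Sigma$.

Denote by $\mathcal S_t$ the solution map of the unforced equations. If $a\in\cX$, $g\in C_c^\infty(\Omega)$, and $\mathcal S_h(a+\PP g)$ is defined for some $h>0$, then
\begin{equation}\label{onestep}
\mathcal S_h(a+\PP g)\in\cA_h(a).
\end{equation}
This is because $\mathcal S_{h-\tau}a_\tau\in\cR_h(a)$, with $a_\tau$ from Lemma~\ref{L_kick}, converges to the left-hand side.

Let $h=T/N$, $t_i=ih$, and $g_i=\int_{t_i}^{t_{i+1}}f\,\dd t$. Define
\[
\bar u(t)\coloneqq u(t)+\PP\int_t^{t_{i+1}}f(s)\,\dd s\qquad\text{for }t\in(t_i,t_{i+1}],
\]
and $\bar u(0)=u(0)$. This path jumps by $\PP g_i$ at $t_i$, for $0\leq i<N$, and ends at~$u(T)$. Between the jumps it is a solution with the force $\bar u\cdot\nabla\bar u-u\cdot\nabla u$, whose $H^k$ norm is at most~$C_kh$. Let $u^N$ start from $u(0)$, have the same jumps, and solve the unforced equations between them. The difference $u^N-\bar u$ is continuous in time and satisfies \eqref{stab} on each subinterval. Therefore $u^N$ exists on $[0,T]$ for large $N$, and $u^N(T)\to u(T)$ in every~$H^k$. Finally, $u^N(T)\in\cA_T(u(0))$ by \eqref{onestep} and~\eqref{trans}.
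\end{proof}

\section{The wall equation}\label{sec_wall}
We now establish Propositions~\ref{P_wall} and~\ref{P_orbit}. A strong wall pressure moves the particles of $\Sigma$ along gradient fields, and the next lemma shows that such motions are enough. Beauchard and Pozzoli \cite{BP} used gradient flows in a similar way to control Schr\"odinger equations.

\begin{Lemma}[Gradient flows]\label{L_grad}
Finite compositions of flows of gradient fields are dense in $\Diff_0(\Sigma)$ in the $C^\infty$ topology.
\end{Lemma}

\begin{proof}
Let $\mathcal G$ be the closure of the group of such compositions, and let $\mathfrak g$ be the set of fields whose flows lie in~$\mathcal G$. On a closed manifold, the Trotter product and commutator formulas converge in $C^\infty$, so $\mathfrak g$ is a Lie algebra. It contains $[\ns h,\ns(h^2)]=2|\ns h|^2\ns h$ for all $h\in C^\infty(\Sigma)$. By polarization, it also contains
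\[
\mathcal T(a,b,c)\coloneqq(\ns a\cdot\ns b)\ns c+(\ns b\cdot\ns c)\ns a+(\ns c\cdot\ns a)\ns b
\]
for all smooth functions $a,b,c$. The Leibniz rule gives
\[
\mathcal T(h,h,ch)-\mathcal T(h,h^2/2,c)=3c\,|\ns h|^2\ns h.
\]
Taking local coordinate functions for $h$ and using a partition of unity, we see that $\mathfrak g$ contains every smooth field. Each element of $\Diff_0(\Sigma)$ is the time-one map of a time-dependent field, and hence a limit of compositions of autonomous flows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_wall}]
Let $\Psi$ be a finite composition of gradient flows, and let $q\in C^\infty(\Sigma)$. We first show that, for a tangent field $a$ and small $\tau$, there is a smooth solution to \eqref{wall} on $[0,\tau]$ with
\begin{equation}\label{move}
v(0)=a,\qquad\|v(\tau)-\Psi_*a-\ns q\|_{H^k}\leq C\tau.
\end{equation}
Here $k\geq3$, and $C$ and the smallness of $\tau$ depend only on $k,\Psi,q$, and a bound for $\|a\|_{H^{k+1}}$.

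Choose $Q\in C_c^\infty((0,1)\times\Sigma)$ such that the flow $\Psi_t$ of $\ns Q$ satisfies $\Psi_1=\Psi$. Since the Hessian of $Q$ is symmetric, the Lie derivative of a $1$-form $m$ along $\ns Q$ is $D_{\ns Q}m+D_m\ns Q$. Hence, for $m\coloneqq(\Psi_t)_*a+t\ns q$ and $\bar v\coloneqq\ns Q+\tau m$, we have
\[
\bar v_t+D_{\bar v}\bar v=\ns\Bigl(Q_t+\frac12|\ns Q|^2+\tau q+\tau t\,\ns Q\cdot\ns q\Bigr)+\tau^2D_mm.
\]
We solve the Burgers equation with the datum $\tau a$ and with only the gradient term as the force. By Lemma~\ref{L_stab}, the solution stays within $C\tau^2$ of $\bar v$ in $H^k$ on $[0,1]$. The rescaling \eqref{scale} gives~\eqref{move}.

Now write $v_0=w_0+\ns q_0$, where $w_0$ is divergence-free on~$\Sigma$. The incompressible Euler equations on a closed surface have a global smooth solution for every smooth divergence-free datum \cite[Chapter~17]{Ta}. Let $(w,\pi)$ be the solution with $w(0)=w_0$. We build a wall trajectory from three pieces.

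On $[0,\tau]$, we use \eqref{move} with $\Psi=\mathrm{id}$ and $q=-q_0$, and we arrive at a field which tends to $w_0$ in $C^\infty$ as $\tau\to0$. On $[\tau,T-\tau]$, we solve \eqref{wall} with the pressure $\pi(t-\tau)$. By Lemma~\ref{L_stab}, this is possible for small $\tau$, and $v(T-\tau)\to w(T)$ in~$C^\infty$. On $[T-\tau,T]$, we use \eqref{move} with arbitrary $\Psi$ and~$q$. Then $v(T)\to\Psi_*w(T)+\ns q$ in~$C^\infty$. By Lemma~\ref{L_grad}, these limits are dense in $\Orb(w(T))$, which equals $\Orb(v_0)$ by~\eqref{kelvin}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_orbit}]
We may treat each component $S$ separately. Let $\alpha_0,\alpha_1$ be the traces of $u_0,u_1$ on $S$, viewed as $1$-forms, and let $\sigma_i=\dd\alpha_i$. If $\sigma_0=0$, then $\alpha_1-\alpha_0$ is exact by \eqref{circ}, and we are done. We thus assume that $2A\coloneqq\int_S|\sigma_0|>0$. Since $\int_S\sigma_0=0$, the positive and negative parts of $\sigma_0$ both have mass~$A$. Replacing $\alpha_1$ by $(1-\varepsilon)\alpha_1$, we may also assume that $\int_S|\sigma_1|<2A$.

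Let $\mathcal C(\alpha)$ be the set of smooth forms in the $C^\gamma$ closure of $\Orb(\alpha)$. A fixed diffeomorphism acts continuously on $C^\gamma$, and so $\beta\in\mathcal C(\alpha)$ implies $\mathcal C(\beta)\subset\mathcal C(\alpha)$. We write the Hodge decomposition as
\[
\alpha=\dd q+\mathcal K(\dd\alpha)+\mathcal H\alpha,
\]
where $\mathcal H$ is the $L^2$ projection onto harmonic forms. The operator $\mathcal K$ maps $L^s$ to $W^{1,s}$ for all $s\in(1,\infty)$. Hence it turns weak-$*$ convergent sequences in $L^\infty$ into convergent sequences in~$C^\gamma$.

\medskip
\noindent\texttt{Step 1.} We find $\Phi_n\in\Diff_0(S)$ such that $\Phi_n^*\sigma_0\to\sigma_1$ weakly-$*$ in $L^\infty$.

\smallskip
Fix a smooth area form $\mu>|\sigma_1|$ of total mass $2A$. The forms $\mu_\pm\coloneqq(\mu\pm\sigma_1)/2$ are positive and have mass~$A$. Given a small $\delta>0$, triangulate $S$ into cells of diameter less than~$\delta$. For a small $\eta>0$, choose in each cell $E$ exactly $\lfloor(1-\delta)\mu_\pm(E)/\eta\rfloor$ smooth closed discs labeled $\pm$, all mutually disjoint and of $\mu$-area~$\eta$. Call these discs~$D_i'$. If $\eta$ is small enough, the discs of either sign have total $\mu$-area between $(1-2\delta)A$ and $(1-\delta)A$.

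Each of the open sets $\{\pm\sigma_0>0\}$ contains finitely many disjoint discs of total $|\sigma_0|$-mass greater than $(1-\delta/2)A$. For small $\eta$, we can therefore find inside them disjoint smooth closed discs $D_i$ of $|\sigma_0|$-mass $\eta$, such that the sign of $\sigma_0$ on $D_i$ is the label of~$D_i'$.

Choose a smooth area form $\nu\geq|\sigma_0|$ which equals $|\sigma_0|$ on the discs~$D_i$. Its mass can be taken arbitrarily close to~$2A$. Hence we may assume that this mass is at most $2A+\delta$, and that there is an area form $\tilde\mu$ of the same mass with $\mu\leq\tilde\mu\leq2\mu$ and $\tilde\mu=\mu$ on the discs~$D_i'$.

There exists $\Phi\in\Diff_0(S)$ with $\Phi(D_i')=D_i$ and $\Phi^*\nu=\tilde\mu$. To see this, first take any $\Psi\in\Diff_0(S)$ with $\Psi(D_i')=D_i$ for all $i$, and write $\Psi^*\nu-\tilde\mu=\dd\beta$. By Stokes' theorem, $\beta$ has zero integral over each~$\p D_i'$. After subtracting an exact form, its pull-back to these circles vanishes. The field $X_t$ defined by $\iota_{X_t}(\tilde\mu+t\,\dd\beta)=-\beta$ is then tangent to the circles. As in Moser's argument \cite{M}, its time-one map pulls $\Psi^*\nu$ back to $\tilde\mu$, and composing it with $\Psi$ gives~$\Phi$.

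We have $|\Phi^*\sigma_0|\leq2\mu$ on $S$, and $\Phi^*\sigma_0=\pm\mu$ on the discs labeled~$\pm$. The complement of the discs has $\mu$-area at most $4\delta A$. Therefore
\[
\sum_E\Bigl|\int_E(\Phi^*\sigma_0-\sigma_1)\Bigr|\leq12\,\delta A,
\]
and letting $\delta\to0$ completes this step.

\medskip
\noindent\texttt{Step 2.} We show that if $\sigma\coloneqq\dd\alpha\neq0$, then $\alpha+h\in\mathcal C(\alpha)$ for every smooth closed form~$h$.

\smallskip
The homology of $S$ is spanned by simple closed curves, each of which may be assumed to pass through a point where $\sigma\neq0$. Near one such curve, take coordinates $(\vartheta,\rho)\in(\R/\Z)\times(-1,1)$ in which the curve is $\{\rho=0\}$. Write $\sigma=s\,\dd\vartheta\wedge\dd\rho$ and $\bar s(\rho)=\int_0^1s\,\dd\vartheta$. After multiplying $\rho$ by a suitable positive function of $\vartheta$, we have $\bar s(0)\neq0$.

Fix $l\in\Z$ and $b\in(0,1/2)$. Let $\psi_n\in C_c^\infty((0,b);[0,1])$ equal $1$ on $[1/n,b-1/n]$, and consider the twists $\Theta_n(\vartheta,\rho)=(\vartheta+l\psi_n(\rho),\rho)$, which belong to $\Diff_0(S)$. The forms $\Theta_n^*\sigma$ are uniformly bounded, and they equal $\sigma$ outside sets whose area tends to zero. By Cartan's formula, $\Theta_n^*\alpha-\alpha$ is the sum of an exact form and of
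\[
\Bigl(\int_0^{l\psi_n(\rho)}s(\vartheta+t,\rho)\,\dd t\Bigr)\dd\rho,
\]
which converges in $L^2$ to $l\,\mathbf 1_{(0,b)}\bar s\,\dd\rho$. The harmonic part of this limit is $\lambda h_0$, where $\lambda=l\int_0^b\bar s$ and $h_0$ is, up to sign, the harmonic form Poincar\'e dual to the curve. Thus $\mathcal K(\Theta_n^*\sigma)\to\mathcal K\sigma$ and $\mathcal H\Theta_n^*\alpha\to\mathcal H\alpha+\lambda h_0$ in $C^\gamma$, and so $\alpha+\lambda h_0\in\mathcal C(\alpha)$. Every $\lambda\in\R$ arises from some $l$ and~$b$. Repeating the argument for each of the curves gives the claim.

\medskip
Finally, $\alpha_1+\mathcal K(\Phi_n^*\sigma_0-\sigma_1)$ differs from $\Phi_n^*\alpha_0$ by a closed form. It belongs to $\mathcal C(\alpha_0)$ by Step~2, and it converges to $\alpha_1$ in $C^\gamma$ by Step~1.
\end{proof}

\section{Exact control away from the wall}\label{sec_exact}
To prove Proposition~\ref{P_exact}, we repeat the construction of Lemma~\ref{L_kick} along the true particle trajectories. This leads to a fixed point problem of the type used in \cite{C1,G1}. We write $Y=C^{k,1/2}(\overline\Omega)$.

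Fix $\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ near~$K$. If $w$ is divergence-free and tangent to $\Sigma$, then its extension by zero is divergence-free in $\R^3$, and so $A[w]\coloneqq\curl(-\Delta)^{-1}(\mathbf 1_\Omega w)$ satisfies $\curl A[w]=w$ in~$\Omega$. We set
\[
\mathcal Bw\coloneqq\curl(\zeta A[w])=\zeta w+\nabla\zeta\times A[w].
\]
The field $\mathcal Bw$ is divergence-free, is supported in $\supp\zeta$, and equals $w$ on~$K$. The operator $\mathcal B$ is bounded in $L^\infty$, and in $Y$ by interior Schauder estimates. Let $G,U,\Phi_t,\varphi_j,\theta_j$ be given by Lemma~\ref{L_return} for the set $\supp\zeta$.

Let $\Lambda>0$ be chosen below, and assume that $\Lambda\tau\leq1$. Denote by $\mathcal W$ the closed convex subset of $C([0,1];C^1(\overline\Omega))$ formed by the divergence-free tangent fields with $\sup_t\|w(t)\|_Y\leq\Lambda\tau$. For $w\in\mathcal W$, let $X_{t,s}$ be the flow of $U+w$ from time $s$ to time~$t$. Then
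\begin{equation}\label{flowest}
\|X_{t,s}\|_Y\leq C,\qquad\|X_{t,s}-\Phi_t\circ\Phi_s^{-1}\|_{C^2}\leq C\Lambda\tau,
\end{equation}
with $C$ independent of $\Lambda$ and~$\tau$. By \eqref{cauchy} and \eqref{divcurl}, no derivative is lost after projecting:
\begin{equation}\label{noloss}
\|\PP(X_{t,s})_*c\|_Y\leq C\|c\|_Y\qquad\text{for }c\in Y.
\end{equation}
We define
\[
\tilde a\coloneqq\PP(X_{1,0})_*a,\qquad g\coloneqq\mathcal B(b-\tilde a),\qquad
(\mathcal Nw)(t)\coloneqq\tau\,\PP\Bigl((X_{t,0})_*a+\sum_j\theta_j(t)(X_{t,1})_*(\varphi_jg)\Bigr).
\]
By \eqref{noloss}, we have $\|\mathcal Nw\|_Y\leq C_1R\tau$, where $C_1$ does not depend on~$\Lambda$. We take $\Lambda=C_1R$, so that $\mathcal N$ maps $\mathcal W$ into itself. By \eqref{lie},
\begin{equation}\label{Neq}
(\mathcal Nw)_t+\curl(\mathcal Nw)\times(U+w)\simeq\tau H,\qquad H\coloneqq\sum_j\theta_j'(X_{t,1})_*(\varphi_jg).
\end{equation}
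Applying $\PP$ shows that $(\mathcal Nw)_t$ is bounded in $C^{k-1,1/2}$, and so $\mathcal N(\mathcal W)$ is relatively compact. If $w_n\to w$ in $\mathcal W$, then the flows converge in $C^k$, by \eqref{flowest} and interpolation. Thus $\mathcal Nw_n\to\mathcal Nw$ in $C([0,1];L^2)$, and by compactness also in~$\mathcal W$. Schauder's theorem now gives a fixed point~$w$.

By \eqref{FU} and \eqref{Neq}, the field $U+w$ solves \eqref{euler}--\eqref{slip} with the force
\[
F+\curl G\times w+\tau H.
\]
For small $\tau$, this force is compactly supported in $(0,1)\times O$, by \eqref{visit}, \eqref{flowest}, and $\Phi_1=\mathrm{id}$. By interpolation, the solution and the force are continuous in time with values in $C^k$ and $C^{k-1}$, respectively. The solution goes from $\tau a$ to $\tau(\tilde a+g)$. After the rescaling \eqref{scale}, we obtain
\[
u(0)=a,\qquad u(\tau)=\tilde a+g=b+(\mathcal B-I)(b-\tilde a).
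\]
Hence $u(\tau)=b$ on $K$, and $\|u(\tau)-b\|_{L^\infty}\leq C\|b-\tilde a\|_{L^\infty}$. Since $\|\tilde a-a\|_{L^\infty}\leq C\|(X_{1,0})_*a-a\|_{C^{0,1/2}}\leq C\tau$ by \eqref{flowest}, Proposition~\ref{P_exact} follows.

\section{Boundary control}\label{sec_bdry}
It remains to prove Corollary~\ref{cor_bdry}. By pushing a small disc of $\Gamma$ outwards, we obtain a smooth bounded connected domain $\Omega'\supset\Omega$ with $\Sigma\setminus\Gamma\subset\p\Omega'$ and $\Omega'\setminus\overline\Omega\neq\emptyset$. In this section, $\PP$ is the Leray projector of $\Omega'$, and $\cX'$ is the analogue of $\cX$ for~$\Omega'$.

The datum $u_0$ need not extend to an element of $\cX'$, so a preliminary step is required. Take any smooth extension of $u_0$ to $\overline{\Omega'}$, and write it as $w_0+\nabla q$ with $w_0\in\cX'$. Then $\Delta q=0$ in $\Omega$ and $\p_\nn q=0$ on $\Sigma\setminus\Gamma$. Let $\lambda\colon[0,\tau]\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ near~$\tau$. We claim that, for small $\tau\in(0,T)$, there is a smooth path $w\colon[0,\tau]\to\cX'$ such that
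\begin{equation}\label{pre}
w_t+\PP\bigl(\curl w\times(w+\lambda\nabla q)\bigr)=0,\qquad w(0)=w_0.
\end{equation}

Let $\mathcal E$ be an extension operator from $\Omega'$ to fields supported in a fixed ball, bounded on every~$H^k$. Start with $m^0=\mathcal Ew_0$. Given $m^n$, set $w^n=\PP(m^n|_{\Omega'})$, and let $m^{n+1}$ be the push-forward of $\mathcal Ew_0$ by the flow of $\mathcal E(w^n+\lambda\nabla q)$ in~$\R^3$. By \eqref{divcurl}, the quantity $y_k^n\coloneqq\|m^n\|_{L^2}+\|\curl m^n\|_{H^{k-1}}$ controls $\|w^n\|_{H^k}$. The standard estimates for the transport equations satisfied by $m^{n+1}$ and $\curl m^{n+1}$ give
\[
\frac{\dd}{\dd t}y_k^{n+1}\leq C_k\bigl((1+y_3^n)y_k^{n+1}+(1+y_k^n)y_3^{n+1}\bigr),\qquad k\geq3,
\]
with $C_k$ independent of $\lambda$ and~$\tau$. For small $\tau$, the case $k=3$ bounds $y_3^n$ on $[0,\tau]$ uniformly in~$n$. The inequality is then linear for each $k>3$, and so every $y_k^n$ is bounded uniformly in $n$ on the same interval. Consequently, $m^n$ is bounded in every~$H^k$. The differences $e^n\coloneqq\|m^{n+1}-m^n\|_{L^2}+\|\curl(m^{n+1}-m^n)\|_{L^2}$ satisfy $\frac{\dd}{\dd t}e^n\leq C(e^n+e^{n-1})$ and $e^n(0)=0$, so they are summable. By \eqref{lie}, the limit of $w^n$ solves \eqref{pre}, and it is smooth in time by the equation.

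In $\Omega$, the field $u=w+\lambda\nabla q$ solves \eqref{euler} with $f=0$, starts from $u_0$, and is tangent to $\Sigma\setminus\Gamma$. Near $t=\tau$, it solves the unforced problem \eqref{euler}--\eqref{slip} in~$\Omega'$. By \eqref{Leps}, for small $\delta$ the field $u_1-L_\delta u_1\in\cX_c$ is within $\varepsilon/2$ of $u_1$ in $L^r(\Omega)$, and its extension by zero belongs to~$\cX'$. We apply Theorem~\ref{T_main}(i) in $\Omega'$ on $[\tau,T]$, with this target and with $O=\Omega'\setminus\overline\Omega$. The restriction of the resulting solution to $\Omega$ has all the properties stated in Corollary~\ref{cor_bdry}.

\end{document}
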